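\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Mfrak}{\mathfrak{M}}
\newcommand{\nfrak}{\mathfrak{n}}
\newcommand{\Ainf}{A_{\rm inf}}
\newcommand{\Acris}{A_{\rm cris}}
\newcommand{\Bcris}{B_{\rm cris}}
\newcommand{\BdR}{B_{\rm dR}}
\newcommand{\Dcris}{D_{\rm cris}}
\newcommand{\DdR}{D_{\rm dR}}
\newcommand{\Rfl}{R^{\rm fl}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

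\title[Lifting torsion crystalline representations]{Lifting torsion crystalline representations, and the scheme structure of the flat deformation space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field of ramification index $e$. We show that a representation of $G_K$ modulo $p^n$ which is torsion crystalline with weights in $[0,h]$ agrees modulo $p^{n-c}$ with a crystalline representation of the same rank, provided that $n>2c$. The constant $c$ is independent of the rank and of the coefficients, and has the optimal order of magnitude $h\log_p(pe)$. It follows that Fontaine's conjecture on limits of crystalline representations remains true for linearly growing weights. We also show that, for $p$ odd and every $K$ with $e\geq p-1$, there are flat deformation rings with $p$-torsion, which are not the scheme theoretic image of the coefficient space.
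\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$. There are two ways to impose the condition of being crystalline on deformations of a representation of $G_K$. One can ask that the deformations to Artinian rings be \emph{torsion crystalline}, that is, quotients of lattices in crystalline representations with Hodge--Tate weights in a fixed interval $[0,h]$ (see \cite{Fo2}, \cite{Liu}). For $h=1$ this is Ramakrishna's flat condition \cite{Rama}. Or one can take the closure of the crystalline points in characteristic $0$, as Kisin does \cite{Ki2}. The two are hard to compare, because the lattices in the first definition have uncontrolled rank and carry no action of the coefficients.

Fontaine's limit conjecture, proved by Berger \cite{Berger} for unramified $K$ and by Liu \cite{Liu} in general, implies that the two rings agree after inverting $p$. A prismatic variant is due to Min \cite{Min}. For $h=1$ and $p$ odd, Pappas and Rapoport \cite[4.c]{PR} asked for the image of their coefficient space $C_K(\rho)$ in the flat deformation space $\Spec\Rfl$. Hellmann \cite{He} showed that set theoretically it is everything. These results concern the generic fiber and the underlying topological space. Here we compare the two conditions modulo $p^n$.

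Let $e$ be the ramification index of $K$ and let $s$ be the least integer with $p^s>e$. For $h\geq1$ put
\[c=c(h)=(14s+5)h.\]
The main result, which holds for all primes $p$, is the following.

\begin{theo}\label{thmA}
Let $\Ocal$ be the ring of integers of a finite extension of $\Q_p$, let $d\geq 1$ and $n>2c$. Let $\rho:G_K\to\GL_d(\Ocal/p^n)$ be torsion crystalline with weights in $[0,h]$. Then there is a crystalline representation $\rho':G_K\to\GL_d(\Ocal)$ with weights in $[0,h]$ such that $\rho'\equiv\rho\bmod p^{n-c}$.
\end{theo}

For a fixed residual representation, the existence of some constant follows from Elkik's theorem \cite{Elkik}, as the generic fiber of the deformation ring is smooth. The point of Theorem \ref{thmA} is that one explicit constant works in all ranks. It is optimal up to a factor of $19$: for $K=\Q_p(\zeta_{p^s})$ the loss is at least $sh$ (Remark \ref{sharp}).

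\begin{cor}\label{corB}
Let $V$ be a free $\Z/p^n$-module with an action of $G_K$ which extends to a finite flat group scheme over $\Ocal_K$. If $c=14s+5$ and $n>2c$, then $V/p^{n-c}V$ is the generic fiber of the $p^{n-c}$-torsion of a $p$-divisible group over $\Ocal_K$.
\end{cor}

Rank independent bounds of this size were known for the extension of \emph{homomorphisms} from the generic fiber, by Bondarko \cite{Bo} and Vasiu--Zink \cite{VZ}.

Gao \cite{Gao} showed that the weights in Fontaine's conjecture may be allowed to grow logarithmically in $n$. In the crystalline case we obtain linear growth, which is the best possible order.

\begin{cor}\label{corC}
A continuous representation $\rho:G_K\to\GL_d(\Z_p)$ is crystalline if and only if, for all large $n$, its reduction modulo $p^n$ is torsion crystalline with weights of absolute value at most $n/(80s)$.
\end{cor}

One might hope that the two deformation rings are simply equal. If $e<p-1$, then $C_K(\rho)\to\Spec\Rfl$ is an isomorphism (\cite{PR}, \cite[Proposition 3.9]{He}). Our second result shows that for every other field the scheme theoretic version of Hellmann's theorem is false.

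\begin{theo}\label{thmD}
Assume that $p$ is odd and $e\geq p-1$. Let $\bar\rho$ be a flat representation which has an unramified character as a direct summand. Then the kernel $\mathfrak k$ of $\Rfl\to\Gamma(C_K(\rho),\Ocal_{C_K(\rho)})$ is not zero, and $\Rfl$ is neither reduced nor flat over $\Z_p$. If $\bar\rho$ is the trivial character and $\zeta_{p^n}\in K$, then $p^{n-1}\mathfrak k\neq0$.
\end{theo}

Theorem \ref{thmA} is modelled on Maranda's theorem for finite groups \cite{Ma}. In place of the order of the group we use a bound for the second Hochschild cohomology of the crystalline quotients of $\Z_p[G_K]$. The bar resolution, used as in \cite{CQ}, reduces this to showing that $H^1_f$ is right exact on crystalline lattices up to $p^c$. For that we make the Bloch--Kato exponential \cite{BK} integral. The ingredients are the theorem of Bhatt and Scholze \cite{BS}, the Frobenius trick of Berthelot and Ogus \cite{BO}, and a bounded linear form on the period ring.

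\section{Notations}

We write $k$ for the residue field of $K$, $W=W(k)$, $K_0=W[1/p]$, and $I_K$ for the inertia group. Let $\pi$ be a uniformizer and $E$ its minimal polynomial over $K_0$. The cyclotomic character $\chi$ has weight $1$. A \emph{crystalline lattice} is a $G_K$-stable $\Z_p$-lattice in a crystalline representation.

For a crystalline lattice $T\neq 0$ with weights in $[0,h]$, let $\Lambda_T$ be the image of $\Z_p[G_K]$ in $\End(T)$. It is finite free over $\Z_p$. Under left multiplication it is a crystalline lattice with weights in $[0,h]$. Under $g\cdot a=ag^{-1}$ it is a crystalline lattice with weights in $[-h,0]$. Both $\Lambda_T$ and $\Lambda_{T'}$ are quotients of $\Lambda_{T\oplus T'}$.

Let $A$ be an associative unital $\Z_p$-algebra. We say that a homomorphism $G_K\to A^\times$ is \emph{of type $[0,h]$} if $\Z_p[G_K]\to A$ factors through some $\Lambda_T$. A finite module is torsion crystalline with weights in $[0,h]$ if and only if it is a module over some $\Lambda_T$. So for matrix algebras over finite rings the two notions agree.

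We use the following known results.

\begin{theo}[{\cite{Liu}}]\label{liu}
Let $L$ be a finite free $\Z_p$-module with an action of $G_K$. If all $L/p^nL$ are torsion crystalline with weights in $[0,h]$, then $L$ is a crystalline lattice with weights in $[0,h]$.
\end{theo}

\begin{theo}[{\cite[2.2.6]{Ki1}, \cite[3.1.1]{BBM}}]\label{bt}
The crystalline lattices with weights in $[0,1]$ are the Tate modules of $p$-divisible groups over $\Ocal_K$. Their finite quotients are the flat modules, that is, the generic fibers of commutative finite flat group schemes of $p$-power order.
\end{theo}

Let $C$ be the completion of $\bar K$, and let $\Ainf\subset\Acris\subset\BdR^+$, $\theta$, $\varphi$ and $t=\log[\varepsilon]$ be as usual. Put $\mu=[\varepsilon]-1$ and $\xi=\mu/\varphi^{-1}(\mu)$. Then $\xi$ generates the kernel of $\theta:\Ainf\to\Ocal_C$, and $\xi\equiv p\bmod\varphi^{-1}(\mu)$.

\begin{prop}[{\cite[5.2, 5.3]{Fo1}, \cite[A3.26]{Ts}}]\label{fontaine}
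The elements $t/\mu$ and $\varphi(\xi)/p$ are units of $\Acris$. One has $\Bcris^{\varphi=1}\cap\BdR^+=\Q_p$. Every element of $\Acris$ is of the form $(1-p^{-h}\varphi)x$ with $x\in\Fil^h\Acris$.
\end{prop}

We put $\tau=p^st$. It is a unit multiple of $\varphi^s(\mu)$ in $\Acris$.

\begin{theo}[{\cite[Theorem 1.2]{BS}, \cite[Lemma 4.26]{BMS}}]\label{prism}
Let $L$ be a crystalline lattice with weights in $[-h,h]$. Then $L$ is the \'etale realization of an $F$-crystal $\mathcal E$ in vector bundles on the absolute prismatic site of $\Ocal_K$. The value $M$ of $\mathcal E$ on $(\Ainf,\varphi(\xi))$ satisfies, $G_K$-equivariantly,
\[\mu^h(L\otimes\Ainf)\subset M\subset\mu^{-h}(L\otimes\Ainf).\]
\end{theo}

The exponent $h$ comes from the proof of \cite[Lemma 4.26]{BMS}, which shows that a finite free Breuil--Kisin--Fargues module stable under the inverse Frobenius contains its \'etale realization. By the bound on the weights this applies to $M\{h\}$ and $M^\vee\{h\}$, and $\Ainf\{1\}=\mu^{-1}\Ainf(1)$.

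Finally let $p$ be odd and let $\bar\rho$ be a flat representation over a finite field $\F$. We write $\Rfl$ for its framed flat deformation ring; for a character this is the usual flat deformation ring. If $\rho$ is the universal deformation, $C_K(\rho)$ denotes the projective $\Rfl$-scheme of locally free Kisin modules of height at most $1$ giving rise to $\rho$. The morphism $C_K(\rho)\to\Spec\Rfl$ is surjective, and is an isomorphism after inverting $p$ \cite[3.5, 3.6, 3.10]{He}. Hence the ideal $\mathfrak k$ of Theorem \ref{thmD} is nilpotent and is killed by a power of $p$.

\section{The lifting theorem and its consequences}

For the applications we need Theorem \ref{thmA} with noncommutative coefficients.

\begin{theo}\label{main}
Let $B$ be an associative $\Z_p$-algebra which is $p$-torsion free and $p$-adically complete. Let $I\subset p^{c+1}B$ be a closed two-sided ideal, and let $\rho:G_K\to(B/p^cI)^\times$ be of type $[0,h]$. Then there is a homomorphism $\rho':G_K\to B^\times$ such that $\rho'\equiv\rho\bmod I$ and such that $\rho'\bmod p^n$ is of type $[0,h]$ for all $n$.
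\end{theo}

The proof is given in section 4. Theorem \ref{thmA} follows by taking $B=M_d(\Ocal)$ and $I=p^{n-c}B$ and applying Theorem \ref{liu}. Corollary \ref{corB} then follows from Theorem \ref{bt}. We now derive further consequences.

\begin{cor}
Let $p$ be odd, $c=c(1)$ and $n>2c$. Every $\Ocal/p^n$-valued point of $\Spec\Rfl$ agrees modulo $p^{n-c}$ with the image of an $\Ocal$-valued point of $C_K(\rho)$.
\end{cor}
\begin{proof}
Theorem \ref{thmA} gives an $\Ocal$-valued point of $\Spec\Rfl$. It lifts to $C_K(\rho)$, because the morphism is proper and is an isomorphism after inverting $p$.
\end{proof}

\begin{cor}
Let $V$ be torsion crystalline with weights in $[0,h]$. Assume that $V\cong\bigoplus_{i=1}^d\Z/p^{n_i}$ as a group, with all $n_i>2c$. Then $p^cV$ is a quotient of a crystalline lattice of rank $d$ with weights in $[0,h]$.
\end{cor}
\begin{proof}
Write $V=L/L'$ with $L=\Z_p^d$. Let $B\subset\End(L)$ be the algebra of endomorphisms preserving $L'$, and let $I=\Hom(L,p^{-c}L')$. Then $B/p^cI=\End(V)$. Moreover $I\subset p^{c+1}B$, since $p^{-2c-1}L'\subset L$. Theorems \ref{main} and \ref{liu} make $L$ a crystalline lattice with $L/p^{-c}L'\cong V/V[p^c]\cong p^cV$.
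\end{proof}

\begin{prop}\label{disc}
Let $\rho_0,\rho_1:G_K\to\GL_d(\Ocal)$ be crystalline with weights in $[0,h]$ and congruent modulo $p^{c+1}$. Then they lie on the same irreducible component of Kisin's framed crystalline deformation ring. In particular they have the same Hodge--Tate weights.
\end{prop}
\begin{proof}
Let $B=M_d(\Ocal\langle x\rangle)$. The linear map $\sigma=(1-x)\rho_0+x\rho_1$ from $\Z_p[G_K]$ to $B$ factors through some $\Lambda_T$, and
\[\sigma(ab)-\sigma(a)\sigma(b)=x(1-x)\,(\rho_1-\rho_0)(a)\,(\rho_1-\rho_0)(b).\]
So Theorem \ref{main} applies with $I=p^{c+2}x(1-x)B$. It gives $\rho':G_K\to\GL_d(\Ocal\langle x\rangle)$ which specializes to $\rho_0$ and $\rho_1$ at $x=0$ and $x=1$.

The representation $\rho'$ is constant modulo $p$ and has finite image modulo each $p^n$. It therefore defines a map from the framed deformation ring to $\Ocal\langle x\rangle$. By Theorem \ref{liu} its specializations at all $x\in\bar\Z_p$ are crystalline with weights in $[0,h]$. Hence the map factors through Kisin's ring. The first claim follows because $\Ocal\langle x\rangle$ is a domain. The second follows because the Hodge type is locally constant on the generic fiber \cite[2.6.2]{Ki2}.
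\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The condition is clearly necessary. Assume that it holds. Put $h_n=\lfloor n/(80s)\rfloor$ and $c_n=c(2h_n)$, so that $c_n\leq 19n/40$. Apply Theorem \ref{thmA} to the twist by $\chi^{h_n}$. For large $n$ we get crystalline representations $\rho_n:G_K\to\GL_d(\Z_p)$ with weights in $[-h_n,h_n]$ and $\rho_n\equiv\rho\bmod p^{n-c_n}$.

Then $\rho_n\equiv\rho_{n+1}\bmod p^{\lceil 21n/40\rceil}$, and $21n/40\geq c_{n+1}+1$ for $n\geq30$. By Proposition \ref{disc}, again after a twist, the weights of $\rho_n$ are eventually constant. Now Theorem \ref{liu} applies to a twist of $\rho$.
\end{proof}

\begin{rem}\label{sharp}
Let $p$ be odd and $K=\Q_p(\zeta_{p^s})$; this is consistent with the meaning of $s$. The image of $\chi$ is topologically generated by $y=1+p^s$. For $T=\bigoplus_{i=0}^h\Z_p(i)$ we have $\Lambda_T=\Z_p[Y]/\prod_{i=0}^h(Y-y^i)$. Hence for $a\in\Z_p$ the character $\chi^a\bmod p^n$ is of type $[0,h]$ whenever
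\[n\leq s(h+1)+\sum_{i=0}^hv_p(a-i).\]
Take $a=p^j>h$ and $n=s(h+1)+j$. A crystalline character with values in $\Z_p^\times$ and weight $i\in[0,h]$ equals $\chi^i$ on $I_K$, so it is not congruent to $\chi^a$ modulo $p^{s+j+1}$. Thus the loss in Theorem \ref{thmA} is at least $sh$, for arbitrarily large $n$. Taking $a\notin\Z$ shows that Corollary \ref{corC} is false with $n/s$ in place of $n/(80s)$.
\end{rem}

\begin{rem}
Theorem \ref{thmA} is false for semistable representations, with any constant. Let $K=\Q_p$ with $p$ odd. Let $\gamma$ be the Kummer cocycle of $p$, and let $\eta$ be the unramified character sending Frobenius to $1+p^n$. Then
\[\rho=\begin{pmatrix}\chi\eta&p^n\gamma\\0&1\end{pmatrix}\bmod p^{2n}\]
is a representation. It is torsion semistable with weights in $[0,1]$, because its entries are matrix coefficients of such lattices.

Suppose that $\rho':G_K\to \GL_2(\Z_p)$ is semistable with weights in $[0,1]$ and congruent to $\rho$ modulo $p^{n+1}$. If $\rho'$ were crystalline, the tr\`es ramifi\'e extension $\gamma\bmod p$ would be flat. So $\rho'$ has semisimplification $\eta'\oplus\eta'\chi$ for some character $\eta'$. For a Frobenius element $g$ with $\chi(g)=-1$ we get $\tr\rho'(g)=0$, whereas $\tr\rho(g)=-p^n$. This is a contradiction.
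\end{rem}

\section{Proof of Theorem \ref{main}}

Put $\kappa=3s+1$ and $z=p^{-2s}\xi$. Let
\[S^+=\Big\{\sum_{i\geq0}a_iz^i\ \Big|\ a_i\in\Ainf\Big\}\subset\BdR^+,\qquad S=S^+[1/z].\]
If $\theta(a_0)=0$, then $a_0\in z\Ainf$. Hence $S^+/z=\Ocal_C$ and $S\cap\Fil^i\BdR=z^iS^+$ for all $i$. The ring $S^+$ is $z$-adically complete. It contains $\Acris$, because $\xi^i/i!\in\Z_pz^i$.

\begin{lem}\label{ring}
\begin{enumerate}
\item[(i)] $\Ocal_K\subset S^+$ and $p^\kappa\tau^{-1}\in S$. In particular $\Bcris\subset S[1/p]$.
\item[(ii)] There is a $K$-linear map $\ell:S[1/p]\to K$ with $\ell(1)=1$, $\ell(S)\subset\Ocal_K$ and $\ell(zS^+)=0$.
\item[(iii)] $\Q_p\cap\tau^{-h}\Acris\subset p^{-\kappa h}\Z_p$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $w\in\Ainf$ lift $\pi$. The usual bound for the different gives $v_p(E'(\pi))<v_p(e)+1\leq s$. So $E'(w)$ divides $p^s+b\xi=p^s(1+p^sbz)$ for some $b\in\Ainf$, and hence it divides $p^s$ in $S^+$. Therefore
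\[E(w)\in\xi\Ainf\subset E'(w)^2zS^+.\]
By Hensel's lemma $E$ has a root in $S^+$ congruent to $w$ modulo $z$. The only such root in $\BdR^+$ is $\pi$, so $\Ocal_K=W[\pi]\subset S^+$.

Up to a unit of $S^+$ we have $\tau=p^s\mu=p^{3s}z\,\varphi^{-1}(\mu)$. The element $\varphi^{-1}(\mu)$ divides $p-\xi=p(1-p^{2s-1}z)$, and hence divides $p$. So $\tau$ divides $p^\kappa z$.

(ii) The $\Ocal_K$-module $Q=S/(\Ocal_K+zS^+)$ is torsion free, as it has an exhaustive filtration with graded pieces $\Ocal_C/\Ocal_K$ and $\Ocal_C$. Since $\Ocal_K=\End(K/\Ocal_K)$ and $K/\Ocal_K$ is injective,
\[{\rm Ext}^1_{\Ocal_K}(Q,\Ocal_K)=\Hom({\rm Tor}_1(Q,K/\Ocal_K),K/\Ocal_K)=0.\]
So $\Ocal_K\to S/zS^+$ has a retraction, which gives $\ell$.

(iii) By (i) we have $\tau^{-h}\Acris\subset p^{-\kappa h}S$. Now apply $\ell$.
\end{proof}

For a crystalline lattice $L$ with weights in $[-h,h]$ put
\[D(L)=(L\otimes\tau^{-h}\Acris)^{G_K}\subset\Dcris(L[1/p]).\]
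This is a left exact functor with values in $W$-modules, and $\varphi D(L)\subset p^{-h}D(L)$. We write $D_K(L)=\Ocal_K\otimes_WD(L)\subset\DdR(L[1/p])$.

\begin{lem}\label{periods}
Inside $L\otimes\Bcris$ we have $L\subset\tau^{-h}\Acris\cdot D(L)$.
\end{lem}
\begin{proof}
Let $\mathcal E$ and $M$ be as in Theorem \ref{prism}. Consider the $G_K$-equivariant map of prisms
\[\varphi^s:(\Ainf,\varphi(\xi))\longrightarrow(\Acris,p).\]
It makes $(\Acris,p)$ an object of the prismatic site of $\Ocal_K$. The structure map $\Ocal_K\to\Acris/p$ is the $p^s$-th power of a ring homomorphism. As $p^s>e$, it kills $\pi$. Hence a power of Frobenius defines a $G_K$-invariant morphism $(W,p)\to(\Acris,p)$ of prisms over $\Ocal_K$, where $(W,p)$ has the structure map $\Ocal_K\to k$. By the crystal property,
\[M':=M\otimes_{\Ainf,\varphi^s}\Acris\cong\mathcal E(W)\otimes_W\Acris\]
has a basis of $G_K$-invariant vectors. Base change of the inclusions in Theorem \ref{prism} gives
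\[\tau^h(L\otimes\Acris)\subset M'\subset\tau^{-h}(L\otimes\Acris).\]
By the second inclusion the invariant basis lies in $D(L)$. The first inclusion now gives the claim.
\end{proof}

\begin{lem}\label{exactD}
Let $f:L_1\to L_2$ be a surjection of crystalline lattices with weights in $[-h,h]$.
\begin{enumerate}
\item[(i)] $p^{2\kappa h}D(L_2)\subset f(D(L_1))$.
\item[(ii)] If $L_2=\Z_p$, there are $x\in p^{-\kappa h}D(L_1)$ and $y\in p^{-\kappa h}D_K(L_1)$ with $y\in\Fil^0$ and $f(x)=f(y)=1$.
\end{enumerate}
\end{lem}
\begin{proof}
For a crystalline representation $V$ define
\[\ell_V:V\otimes\Bcris=\Dcris(V)\otimes_{K_0}\Bcris\xrightarrow{\ 1\otimes\ell\ }\Dcris(V)\otimes_{K_0}K=\DdR(V).\]
Fix a $W$-linear retraction $\Ocal_K\to W$, and let $\ell^0_V$ be the composite of $\ell_V$ with the induced map $\DdR(V)\to\Dcris(V)$. Both maps are functorial in $V$ and are the identity on $\Dcris(V)$. If $V=L[1/p]$ has weights in $[-h,h]$, Lemmas \ref{ring} and \ref{periods} give, for $i\geq0$,
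\begin{equation}\label{bound}
\begin{aligned}
\ell_V(L\otimes\tau^{-i}\Acris)&\subset p^{-\kappa(h+i)}D_K(L),\\
\ell^0_V(L\otimes\tau^{-i}\Acris)&\subset p^{-\kappa(h+i)}D(L).
\end{aligned}
\end{equation}

Moreover $\ell_V(V)\subset\Fil^0\DdR(V)$. To see this, choose a basis $d_j$ of $\DdR(V)$ adapted to the filtration, with $d_j$ of degree $w_j$. An element of $V$ has the form $\sum d_j\otimes b_j$ with $b_j\in S[1/p]\cap\Fil^{-w_j}\BdR$. If $w_j<0$, then $\ell(b_j)=0$.

For (i), lift a given element of $D(L_2)$ to $L_1\otimes\tau^{-h}\Acris$, apply $\ell^0_V$ with $V=L_1[1/p]$, and use (\ref{bound}) with $i=h$. For (ii), choose $v\in L_1$ with $f(v)=1$ and put $x=\ell^0_V(v)$, $y=\ell_V(v)$.
\end{proof}

\begin{lem}\label{fund}
Let $\alpha\in p^{-h}\tau^{-h}\Acris$ and $\beta\in\tau^{-h}S^+$. Then there is $b\in p^{-(2s+1)h}\tau^{-h}\Acris$ with $(1-\varphi)b=\alpha$ and $b-\beta\in\BdR^+$.
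\end{lem}
\begin{proof}
Write $\tau^h\beta=\sum a_iz^i$ and put $b_0=\tau^{-h}\sum_{i<h}a_iz^i$. Then $b_0\in p^{-2sh}\tau^{-h}\Ainf$ and $b_0-\beta\in\BdR^+$. Since $\varphi(\tau)=p\tau$, we have
\[\alpha-(1-\varphi)b_0\in p^{-(2s+1)h}\tau^{-h}\Acris.\]
By Proposition \ref{fontaine} this element equals $(1-\varphi)b'$ for some $b'$ in $p^{-(2s+1)h}\tau^{-h}\Fil^h\Acris$. Take $b=b_0+b'$.
\end{proof}

We call a continuous cocycle $\gamma:G_K\to L$ \emph{crystalline} if the extension $L\oplus\Z_pv$ with $gv=v+\gamma(g)$ is a crystalline lattice. If $L$ is crystalline, this holds whenever $\gamma(g)=(g-1)b$ for some $b\in L\otimes\Bcris$.

\begin{prop}\label{key}
Let $f:L_1\to L_2$ be a surjection of crystalline lattices with weights in $[-h,h]$, and let $\gamma:G_K\to L_2$ be a crystalline cocycle. Then there is a crystalline cocycle $\gamma_1:G_K\to L_1$ with $f\circ\gamma_1=p^c\gamma$.
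\end{prop}
\begin{proof}
Apply Lemma \ref{exactD}(ii) to $L_2\oplus\Z_pv\to\Z_p$, and put
\[b_2=v-x,\qquad\alpha_2=\varphi(x)-x,\qquad\beta_2=y-x.\]
These elements have image $0$ under the projection to $\Z_p$. Hence
\[b_2\in p^{-\kappa h}L_2\otimes\tau^{-h}\Acris,\qquad\alpha_2\in p^{-\kappa h-h}D(L_2),\qquad\beta_2\in p^{-\kappa h}D_K(L_2).\]
They satisfy $(g-1)b_2=\gamma(g)$ and $(1-\varphi)b_2=\alpha_2$. Also $b_2-\beta_2=v-y$ lies in $L_2\otimes\BdR^+$.

By Lemma \ref{exactD}(i) we can lift $\alpha_2$ and $\beta_2$ to
\[\alpha_1\in p^{-3\kappa h-h}D(L_1),\qquad\beta_1\in p^{-3\kappa h}D_K(L_1)\subset p^{-3\kappa h}L_1\otimes\tau^{-h}S^+.\]
Put $r=3\kappa h+(2s+1)h$, so that $r+\kappa h=c$. Lemma \ref{fund}, applied to the coordinates in a basis of $L_1$, gives $b_1\in p^{-r}L_1\otimes\tau^{-h}\Acris$ with
\[(1-\varphi)b_1=\alpha_1,\qquad b_1-\beta_1\in L_1\otimes\BdR^+.\]

Since $\alpha_1$ and $\beta_1$ are $G_K$-invariant, $(g-1)b_1$ is fixed by $\varphi$ and lies in $L_1\otimes\BdR^+$. So it lies in $L_1[1/p]$, and then in $p^{-c}L_1$ by Lemma \ref{ring}(iii). In the same way $f(b_1)-b_2\in p^{-c}L_2$. Choose $w\in p^{-c}L_1$ with $f(w)=f(b_1)-b_2$. Then $\gamma_1(g)=p^c(g-1)(b_1-w)$ is the required cocycle.
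\end{proof}

From now on all cochains are $\Z_p$-multilinear. For a $1$-cochain $\eta$ with values in a bimodule we write $\delta\eta(a,b)=a\eta(b)-\eta(ab)+\eta(a)b$.

\begin{prop}\label{hoch}
Every $\Lambda=\Lambda_T$ is a quotient of some $\Lambda'=\Lambda_{T'}$ with the following property. For every Hochschild $2$-cocycle $\omega$ of $\Lambda$, with values in any $\Lambda$-bimodule, the pull back of $p^c\omega$ to $\Lambda'$ is a coboundary.
\end{prop}
\begin{proof}
Let $\Omega$ be the kernel of the multiplication $\Lambda\otimes\Lambda\to\Lambda$, with the derivation $da=a\otimes1-1\otimes a$. Let $P=\Lambda\otimes\Lambda\otimes\Lambda$ with its outer bimodule structure. The map
\[f:P\to\Omega,\qquad a\otimes b\otimes a'\mapsto a\,(db)\,a'\]
is a surjection of bimodules. Let $G_K$ act on bimodules by conjugation. Then $\Lambda\otimes\Lambda$, $\Omega$ and $P$ are crystalline lattices with weights in $[-h,h]$.

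Derivations $\partial$ of $\Z_p[G_K]$ correspond to cocycles by $\gamma(g)=\partial(g)g^{-1}$. The cocycle of $d$ is $g\mapsto g\otimes g^{-1}-1\otimes1$. It is crystalline, since its extension is the sublattice $\Omega\oplus\Z_p(1\otimes1)$ of $\Lambda\otimes\Lambda$. By Proposition \ref{key} there is a derivation $\partial:\Z_p[G_K]\to P$ with $f\partial=p^cd$ whose cocycle $\gamma_1$ is crystalline.

Let $T'=\Lambda\oplus P$ be the ring in which $P$ is an ideal of square zero. Let $g\in G_K$ act on $T'$ by left multiplication with $(g,\partial g)$. Let $P\oplus\Z_pv$ be the extension defined by $\gamma_1$, and let $G_K$ act on $\Lambda$ from the left. The map
\[(P\oplus\Z_pv)\otimes\Lambda\to T',\qquad x\otimes a\mapsto(0,xa),\quad v\otimes a\mapsto(a,0)\]
is equivariant and surjective. So $T'$ is crystalline. Its weights lie in $[0,h]$, because it is an extension of two left $\Lambda$-modules. The algebra $\Lambda'=\Lambda_{T'}$ is the image of $\Z_p[G_K]$ in the ring $T'$. Hence $\Lambda$ is a quotient of $\Lambda'$, and $\partial$ factors through $\Lambda'$.

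Put $\iota(a)=1\otimes a\otimes1$. Then $\eta=p^c\iota-\partial$ is a $1$-cochain of $\Lambda'$ with values in $\ker f$, and $\delta\eta=p^c\delta\iota$. By exactness of the bar resolution, $\ker f$ is the cokernel of $\Lambda^{\otimes5}\to\Lambda^{\otimes4}$. This means that every $2$-cocycle is of the form $\omega=\omega_*\circ\delta\iota$ for a bimodule map $\omega_*$ defined on $\ker f$. Then $p^c\omega=\delta(\omega_*\circ\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho$ factor through $\Lambda=\Lambda_T$, and choose a $\Z_p$-linear lift $\sigma:\Lambda\to B$. As $B$ is $p$-torsion free, there is a unique bilinear map $\omega$ with values in $I$ such that
\[\sigma(a)\sigma(b)-\sigma(ab)=p^c\omega(a,b).\]
The module $I/I^2$ is a $\Lambda$-bimodule through $\rho$. By associativity, $\omega\bmod I^2$ is a $2$-cocycle. Proposition \ref{hoch} gives a $1$-cochain of $\Lambda'$ in $I/I^2$ with coboundary $p^c\omega$. Lift it to a linear map $\eta:\Lambda'\to I$.

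Then $\sigma-\eta$ is multiplicative modulo $I^2$. It is also unital modulo $I^2$, since the image of $1$ is an idempotent congruent to $1$ modulo $I$. Now $I^2\subset p^{c+1}I$. So we obtain a homomorphism
\[\rho_1:G_K\to(B/p^c(pI))^\times\]
of type $[0,h]$ with $\rho_1\equiv\rho\bmod I$.

Repeat this with $pI,p^2I,\dots$ in place of $I$. We get $\rho_j:G_K\to(B/p^{c+j}I)^\times$ of type $[0,h]$ with $\rho_{j+1}\equiv\rho_j\bmod p^jI$. Since $B$ is complete and $I$ is closed, the limit $\rho'$ has the required properties.
\end{proof}

\begin{rem}
The finiteness of $k$ was not used in this section. Theorems \ref{thmA} and \ref{main} therefore hold for every complete discretely valued field of mixed characteristic with perfect residue field.
\end{rem}

\section{Proof of Theorem \ref{thmD}}

Let $p$ be odd and write $e=(p-1)m+q$ with $m\geq1$ and $0\leq q\leq p-2$. We call a finite $\Z_p[G_K]$-module \emph{connected} if it is the generic fiber of some connected finite flat group scheme. This class is stable under sums and subquotients. Let $N\subset\Z_p[[I_K]]$ be the annihilator of all connected modules.

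\begin{lem}\label{ann}
A finite continuous $\Z_p[G_K]$-module $V$ killed by $N$ is connected.
\end{lem}
\begin{proof}
By compactness, the annihilator of $V$ in $\Z_p[[I_K]]$ contains that of a single connected module $V'$. So $V$ is an $I_K$-subquotient of a power of $V'$. It is then a $G_{K'}$-subquotient for some finite unramified extension $K'$, and has a connected model over $\Ocal_{K'}$. The Weil restriction of this model is finite flat and connected, and its generic fiber contains $V$.
\end{proof}

For a character $\psi:G_K\to A^\times$ with $A$ a finite $\Z_p$-algebra, let $\nfrak(\psi)$ be the ideal generated by $\psi(N)$. By the lemma it is the smallest ideal modulo which $\psi$ is connected.

We use Kisin's classification \cite[Theorem 0.5]{Ki1} in its contravariant form. Let $(M,\Phi)$ be an \'etale $\varphi$-module over $k((u))$. Call a $k[[u]]$-lattice $\Mfrak\subset M$ \emph{admissible} if
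\[u^e\Mfrak\subset k[[u]]\cdot\Phi(\Mfrak)\subset\Mfrak.\]
Admissible lattices are anti-equivalent to finite flat group schemes killed by $p$. The group scheme is connected if and only if $\Phi$ is topologically nilpotent on $\Mfrak$; we then call $\Mfrak$ connected. Let $K_\infty$ be generated by a compatible system of $p$-power roots of $\pi$. Restriction to $G_{K_\infty}$ is fully faithful on flat modules \cite[3.4.3]{Br}. Hence the models of a flat module killed by $p$ correspond to the admissible lattices in its $\varphi$-module.

Let $A=\F_p[x]/(x^r)$ and $f\in1+xA((u))$. Let $M_f=A\otimes k((u))$ with $\Phi=f\varphi$, where $\varphi$ is the identity on $A$ and the $p$-th power on $k((u))$. If $M_f$ has an $A$-stable admissible lattice, we get a flat character $\psi_f:G_K\to A^\times$. Its reduction is tame and trivial on $G_{K_\infty}$, hence trivial.

\begin{lem}\label{examples}
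In each of the following cases $\psi_f$ is defined, and $\nfrak(\psi_f)$ is the socle $(x^{r-1})$ of $A$.
\begin{enumerate}
\item[(i)] $r=2$ and $f=1+xu^{-a}$, where $pm-p+q<a<pm$.
\item[(ii)] $q\geq1$, $r=pm+1$ and $f=(1-xu^{-1})^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Every lattice has a basis $xu^i$, $u^j(1+xg)$ with $g\in k((u))$. In this basis $\Phi$ has the matrix
\[\begin{pmatrix}u^{(p-1)i}&u^{pj-i}w\\0&u^{(p-1)j}\end{pmatrix},\qquad w=u^{-a}+g^p-g.\]
The lattice is admissible if and only if $0\leq i,j\leq m$ and both $u^{pj-i}w$ and $u^{e+j-pi}w$ are integral. This holds for $(i,j,g)=(0,m,0)$, and that lattice is $A$-stable.

Since $a$ is positive and prime to $p$, the element $w$ has a pole of order at least $a$. A connected lattice has $i\geq1$, which would force $a\leq e+m-p=pm-p+q$. So $\nfrak(\psi_f)\neq0$. Modulo $x$ the lattice $uk[[u]]$ is admissible and connected. Hence $\nfrak(\psi_f)=(x)$.

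(ii) Put $n_i=m-\lfloor i/p\rfloor$ and $\Mfrak_0=\bigoplus_{i=0}^{pm}x^iu^{n_i}k[[u]]$. This lattice is $A$-stable. It is $\Phi$-stable, because
\[\Phi(x^iu^{n_i})=\sum_{l\geq i}x^lu^{pn_i+i-l}\qquad\text{and}\qquad pn_i+i\geq pm\geq n_l+l.\]
The remaining condition for admissibility is
\[u^e(1-xu^{-1})x^iu^{n_i}\in\bigoplus_lx^lu^{pn_l}k[[u]]\qquad\text{for all } i.\]
It holds since $e-1\geq(p-1)n_i$ and $n_{i+1}\leq n_i$. For $i<pm$ we have $n_i\geq1$, so the image of $\Mfrak_0$ modulo $x^{pm}$ is connected. Hence $\nfrak(\psi_f)\subset(x^{pm})$.

It remains to show that no admissible lattice $\Mfrak\subset M_f$ is connected. Let $\Mfrak^\perp$ be its dual for the pairing which takes the coefficient of $x^{pm}$ in a product. Admissibility implies that $\Mfrak^\perp$ is stable under $u^ef^{-1}\varphi$. So $u^m\Mfrak^\perp$ is stable under $(u^q-xu^{q-1})\varphi$. This operator turns a pole of order $n\geq1$ into a pole of order at least $pn-q>n$, as the coefficient of $u^{q-pn}$ shows. Since a lattice is bounded, $u^m\Mfrak^\perp\subset A\otimes k[[u]]$. By duality $u^m\in\Mfrak$. But
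\[\Phi^n(u^m)=u^{p^nm}\prod_{i<n}(1-xu^{-p^i})^{-1},\]
and for $n\geq1$ the coefficient of $x^{pm}$ in this element lies in $1+uk[[u]]$. So $\Phi^n(u^m)$ does not tend to $0$.
\end{proof}

\begin{prop}\label{lambda}
There are a flat deformation $\psi$ of the trivial character to a finite local $\F_p$-algebra, and an element $\lambda\in N$ of augmentation $0$, such that $\psi(\lambda)\neq0$.
\end{prop}
\begin{proof}
Let $(A_1,f_1)$ be as in Lemma \ref{examples}(i) with $a=pm-1$. If $q=0$, let $(A_2,f_2)$ be as in (i) with $a=pm-2$. If $q\geq1$, let $(A_2,f_2)$ be as in (ii). Put
\[A=A_1\times_{\F_p}A_2,\qquad f=(f_1,f_2),\qquad\psi=(\psi_{f_1},\psi_{f_2}).\]
Then $\psi$ is flat. The socle of $A$ is the sum of the socles of $A_1$ and $A_2$. By Lemma \ref{examples} the ideal $\nfrak(\psi)$ lies in this plane and surjects onto both summands.

Let $\iota$ be the automorphism of $A$ which is $x\mapsto(-1)^ax$ on a factor of type (i) and $x\mapsto-x$ on a factor of type (ii). Then $f$ is fixed by $\iota$ combined with $u\mapsto-u$. This substitution commutes with $\varphi$, and preserves admissibility and connectedness of lattices. The $\varphi$-module of $\psi$ modulo an ideal $\mathfrak a$ is $(A/\mathfrak a)^\vee\otimes k((u))$ with $\Phi=f\varphi$. It follows that $\nfrak(\psi)$ is stable under $\iota$.

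Now $\iota$ acts on the two summands by the opposite signs $(-1)^{pm-1}$ and $(-1)^{pm}$. So $\nfrak(\psi)$ is the whole plane, which is not a principal ideal. On the other hand, let $N^0\subset N$ be the kernel of the augmentation. Then $N/N^0$ is an ideal of $\Z_p$, hence cyclic. Therefore $\psi(N^0)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\psi:G_K\to A^\times$ and $\lambda$ be as in Proposition \ref{lambda}. Put $y=\tr\rho(\lambda)\in\Rfl$.

Let $V$ be the generic fiber of a finite flat group scheme, and let $V^0$ be that of its identity component. Then $\lambda V\subset V^0$, because $\lambda$ has augmentation $0$. Also $\lambda V^0=0$, because $\lambda\in N$. In particular $\lambda^2$ kills every flat module.

Consider a point of $C_K(\rho)$ with values in a finite local ring. It defines a model of the corresponding deformation $V$, and $V^0$ and $V/V^0$ are free over that ring by \cite[1.2.11]{Ki3}. Hence $\lambda$ has trace $0$ on $V$. So $y$ vanishes in the completed local rings at all closed points of $C_K(\rho)$, which means $y\in\mathfrak k$.

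Write $\bar\rho=\bar\eta\oplus\bar\rho'$ with $\bar\eta$ an unramified character. Then $\bar\eta\psi\oplus\bar\rho'$ is a flat deformation over $A\otimes\F$. As $\bar\rho'(\lambda)$ is nilpotent, $y$ specializes to $\psi(\lambda)\neq0$. Thus $\mathfrak k\neq0$. Since $\mathfrak k$ is nilpotent and $p$-power torsion, $\Rfl$ is neither reduced nor flat.

Finally let $\bar\rho$ be the trivial character and $\zeta_{p^n}\in K$. Then $q=0$, and $\psi=1+x_1\gamma_1+x_2\gamma_2$ with $\gamma_i\in\Hom(G_K,\F_p)$. The lattices found in Lemma \ref{examples}(i) have diagonal entries $1$ and $u^e$, so they define extensions of $\Z/p$ by $\mu_p$. Hence the $\gamma_i$ are Kummer classes of units. The Kummer classes modulo $p^n$ of the same units give a flat lift $\tilde\psi$ of $\psi$ to
\[(\Z/p^n)[x_1,x_2]/(x_1,x_2)^2.\]
This ring is free over $\Z/p^n$, and $\tilde\psi(\lambda)$ is not zero modulo $p$. Therefore $p^{n-1}y\neq0$.
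\end{proof}

\end{document}
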